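\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\sfd}{\mathsf d}
\newcommand{\TP}{\mathsf{TP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\ve}{\varepsilon}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Isoperimetric and logarithmic Sobolev inequalities\\ under two-point curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
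We prove that if the integral of the weighted Ricci curvature along every minimizing geodesic is bounded from below by a function of its length, then a sharp isoperimetric inequality \`a la Bakry--Ledoux holds, and the logarithmic Sobolev constant is at least the spectral gap of a one-dimensional model. This determines the optimal logarithmic Sobolev constants for Gaussian mixtures, for log-Lipschitz perturbations of strongly log-concave measures, and for ground states of convex domains. For log-Lipschitz perturbations the whole optimal isoperimetric profile is also obtained.
\end{abstract}

\section{Introduction}

Half-spaces solve the isoperimetric problem for the Gaussian measure \cite{Borell,ST}. For most other measures the optimal sets are unknown, and one looks instead for a comparison with a one-dimensional model. Given a probability measure $\mu$ on a Riemannian manifold and a Borel set $A$, write
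\[
A^{r}:=\{x:\sfd(x,A)<r\},\qquad \mu^{+}(A):=\liminf_{r\downarrow0}\frac{\mu(A^{r})-\mu(A)}{r}.
\]
Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function, and let $\I_{\gamma}:=\varphi\circ\Phi^{-1}$. Bakry and Ledoux \cite{BL} proved that
\begin{equation}\label{E:BL}
\mu^{+}(A)\geq \I_{\gamma}(\mu(A))
\end{equation}
when the weighted Ricci curvature of $\mu$ is at least $1$. Under the same assumption $\rho(\mu)\geq1$, by the theorem of Bakry and \'Emery \cite{BE}. Here $\rho(\mu)$ is the largest $\rho$ such that
\begin{equation}\label{E:LSI}
\rho\,\Ent_{\mu}(f^{2})\leq 2\int|\nabla f|^{2}\,d\mu,\qquad
\Ent_{\mu}(f^{2}):=\int f^{2}\log\frac{f^{2}}{\int f^{2}\,d\mu}\,d\mu,
\end{equation}
for all bounded $C^{1}$ functions $f$.

E.~Milman \cite{Mil} found the sharp isoperimetric models for arbitrary bounds on curvature, dimension and diameter. Klartag \cite{Klartag} recovered them by localization, which reduces the problem to densities on geodesics, and Cavalletti and Mondino \cite{CM} carried this method to metric measure spaces. In all these works the curvature is bounded pointwise, so that the one-dimensional densities have a concavity property.

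Cavalletti and Santarcangelo \cite{CS} showed that localization can give sharp results when no concavity is left. Under the Measure-Contraction property, the densities only satisfy an inequality relating their values at two points. Using it on both sides of a given point, they bound the density at that point from below. Equality holds for a density made of two pieces that meet at the point, and the isoperimetric inequality follows. Such densities are also extremal for the Poincar\'e inequality \cite{HM}. We apply this idea to a different class of measures.

\subsection{Isoperimetric inequality under two-point curvature bounds}

Many measures of interest have negative curvature somewhere, but positive curvature on average along long geodesics. For $\mu=e^{-U}\mathrm{vol}$ this is expressed by asking that
\begin{equation}\label{E:TPintro}
\int_{0}^{\ell}(\Ric+\nabla^{2}U)(\dot\gamma,\dot\gamma)\,dt\geq\omega(\ell)
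\end{equation}
for every unit speed minimizing geodesic $\gamma$ of length $\ell$. We call this condition $\TP(\omega)$; Definition \ref{D:TP} allows $U$ to be only locally Lipschitz. In $\R^{n}$ it reads
\[
\Big\langle\nabla U(y)-\nabla U(x),\frac{y-x}{|y-x|}\Big\rangle\geq\omega(|y-x|).
\]
If the diameter is at most $D\in(0,\infty]$, the associated model is the even probability measure on $(-D/2,D/2)$ given by
\begin{equation}\label{E:model}
\nu_{\omega}:=\frac{1}{Z}\,e^{-W}dx,\qquad W(x):=\frac12\int_{0}^{|x|}\omega(2t)\,dt .
\end{equation}
We denote its spectral gap by $\lambda_{\omega}$.

Conditions of this type come from coupling by reflection. They are known to bound the spectral gap of $\mu$ by that of the model (Chen--Wang \cite{CW}, Andrews--Clutterbuck \cite{AC}), and to give exponential contraction in Wasserstein distance (Eberle \cite{Eberle}). Logarithmic Sobolev and isoperimetric inequalities are also available, see e.g.\ \cite{CW2,CE}. To our knowledge their optimal constants have remained unknown, even in the two most studied cases.

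The first case is that of \emph{Gaussian mixtures} $\mu=\sigma*\gamma_{n}$, where $\gamma_{n}$ is the standard Gaussian measure and $\sigma$ is supported in a ball of radius $R$. Zimmermann \cite{Zim} proved \eqref{E:LSI} on the line, and Bardet, Gozlan, Malrieu and Zitt \cite{BGMZ} conjectured a dimension-free bound. Chen, Chewi and Niles-Weed \cite{CCN} proved the conjecture with $1/\rho(\mu)\leq6(4R^{2}+1)e^{4R^{2}}$. The best bound we know is $1/\rho(\mu)\leq e^{R^{2}}$, due to Mikulincer and Shenfeld \cite{MS}.

The second case is that of \emph{log-Lipschitz perturbations}, where a measure of curvature at least $1$ is multiplied by the exponential of an $L$-Lipschitz function \cite{AS,FMS}. In $\R^{n}$, Brigati and Pedrotti \cite{BP} obtained $1/\rho(\mu)\leq e^{L^{2}+4L}$.

The bounds in \cite{MS,BP} are squares of Lipschitz constants of maps transporting $\gamma_{n}$ to $\mu$. That method cannot go below $e^{R^{2}}$ or $e^{L^{2}}$, and we shall see that the true exponents are half as large.

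\begin{theorem}\label{T:main}
Let $(M,g,\mu)$ satisfy $\TP(\omega)$. For every Borel set $A$ with $0<\mu(A)<1$ and every $r\in(0,D)$,
\begin{equation}\label{E:enlarge}
\Phi^{-1}(\mu(A^{r}))\geq\Phi^{-1}(\mu(A))+2\,\Phi^{-1}\big(\nu_{\omega}((-D/2,r/2))\big),
\end{equation}
and consequently
\begin{equation}\label{E:iso}
\mu^{+}(A)\geq\frac{\sqrt{2\pi}}{Z}\;\I_{\gamma}(\mu(A)).
\end{equation}
Moreover
\begin{equation}\label{E:mainLSI}
\rho(\mu)\geq\lambda_{\omega}.
\end{equation}
If $\omega$ is convex and $\omega(0)\leq0$, the three inequalities are sharp: $\nu_{\omega}$ satisfies $\TP(\omega)$ and gives equality in \eqref{E:mainLSI}, in \eqref{E:enlarge} for $A=(-D/2,-r/2)$, and in \eqref{E:iso} for $A=(-D/2,0)$.
\end{theorem}

For $\omega(r)=r$ one recovers the theorems of Bakry--Ledoux and Bakry--\'Emery. Other choices give the following optimal constants.

\begin{corollary}\label{C:examples}
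\leavevmode
\begin{itemize}
\item[i)] Among the mixtures $\mu=\sigma*\gamma_{n}$ with $\mathrm{diam}(\mathrm{supp}\,\sigma)\leq2R$, the constant $\rho(\mu)$ is smallest for two equal atoms at distance $2R$. Its minimum is the spectral gap $\lambda$ of $\frac12N(-R,1)+\frac12N(R,1)$, and
\[
\frac1\lambda\leq2+\frac{2\sqrt{2\pi}}{R}\,e^{R^{2}/2},\qquad
\frac1\lambda\sim\Big(\frac\pi2\Big)^{3/2}\frac{e^{R^{2}/2}}{R}\quad\text{as }R\to\infty.
\]
\item[ii)] Let $\mu=e^{-U}\mm$, where $\mm$ has weighted Ricci curvature at least $1$ and $U$ is $L$-Lipschitz. Then $\rho(\mu)$ is at least the spectral gap $\lambda$ of the density proportional to $e^{-x^{2}/2+L|x|}$. This is sharp in every dimension, and
\[
\frac1\lambda\leq1+\sqrt{2\pi}\int_{0}^{L}e^{s^{2}/2}\,ds,\qquad
\frac1\lambda\sim\sqrt{2\pi}\,\frac{e^{L^{2}/2}}{L}\quad\text{as }L\to\infty.
\]
\item[iii)] Let $\Omega\subset\R^{n}$ be a smooth, bounded, uniformly convex domain of diameter $D$. Let $\phi$ be the normalized first Dirichlet eigenfunction of $-\Delta+Q$, with $Q$ smooth and convex on $\overline\Omega$. Then $\mu=\phi^{2}dx$ satisfies
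\[
\rho(\mu)\geq\frac{3\pi^{2}}{D^{2}},\qquad \mu^{+}(A)\geq\frac{2\sqrt{2\pi}}{D}\,\I_{\gamma}(\mu(A)).
\]
Both constants are attained when $\Omega$ is an interval and $Q=0$.
\end{itemize}
\end{corollary}

Part iii) strengthens the fundamental gap theorem of \cite{AC} to a logarithmic Sobolev inequality with the same constant. The Bakry--\'Emery criterion, applied to the estimate in \cite{AC}, gives only $2\pi^{2}/D^{2}$. For mixtures supported in a ball, \eqref{E:iso} already follows from \cite{MS}.

Inequality \eqref{E:iso} is attained at volume $1/2$. For a general $\omega$ we do not determine the optimal bound at the other volumes, but for log-Lipschitz perturbations we do. Set
\[
\vartheta(p):=\int_{0}^{\infty}e^{ps-s^{2}/2}\,ds=\frac{\Phi(p)}{\varphi(p)}.
\]
This function increases from $0$ to $\infty$. Hence for $v\in(0,1)$ we can define $p_{v}\in\R$ and $\I_{L}(v)$ by
\begin{equation}\label{E:IL}
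v=\frac{\vartheta(L+p_{v})}{\vartheta(L+p_{v})+\vartheta(L-p_{v})},\qquad
\I_{L}(v):=\frac{1}{\vartheta(L+p_{v})+\vartheta(L-p_{v})}.
\end{equation}

\begin{theorem}\label{T:profile}
Let $\mu$ be as in Corollary \ref{C:examples} ii). For every Borel set $A$ with $0<\mu(A)<1$,
\[
\mu^{+}(A)\geq\I_{L}(\mu(A)).
\]
For each $v\in(0,1)$ and each dimension, equality holds for some $\mu$ and some $A$ with $\mu(A)=v$.
\end{theorem}

Localization reduces these statements to densities on an interval which may have many local maxima. As in \cite{CS}, we do not solve the isoperimetric problem for each of them. We bound the density from below at every point by comparing the two sides of that point (Propositions \ref{P:lower} and \ref{P:lowerL}). For Theorem \ref{T:profile} we follow the scheme of \cite{CS} closely, and the extremal densities again consist of two pieces and depend on the volume.

For Theorem \ref{T:main} the comparison is made by a two-point maximum principle of the kind used in \cite{AC}. We apply it to the monotone transport from the Gaussian measure, as Caffarelli \cite{Caf} did with a different maximum principle, and to the logarithm of a minimizer of Rothaus' functional \cite{Rothaus}. Lipschitz estimates for such logarithms were used by Salez and Youssef \cite{SY} for Markov chains. Two-point estimates for Hamilton--Jacobi equations appear in \cite{Conforti}, and localization was combined with the estimate of \cite{AC} in \cite{ABF} to study the spectral gap.

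Section \ref{S:back} fixes the setting and describes the model. Section \ref{S:oned} contains the one-dimensional results. In Section \ref{S:final} we recall localization and prove the statements above.

\section{Backgrounds}\label{S:back}

Throughout, $D\in(0,\infty]$ and $\omega:[0,D)\to\R$ is a continuous function such that the normalizing constant $Z$ in \eqref{E:model} is finite.

We consider a smooth Riemannian manifold $(M,g)$ without boundary, of diameter at most $D$, in which any two points are joined by a minimizing geodesic. Completeness is not required, so open convex subsets of $\R^{n}$ are included. We fix a reference measure $\mm=e^{-U_{0}}\mathrm{vol}$ with $U_{0}$ smooth, and assume that
\[
\Ric_{\mm}:=\Ric+\nabla^{2}U_{0}
\]
is bounded from below by some constant, whose value plays no role. Finally, $\mu=e^{-U}\mm$ is a probability measure with finite first moment, and $U$ is locally Lipschitz.

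We use the Gaussian isoperimetric inequality on the line \cite{Borell,ST} in the form
\begin{equation}\label{E:gauss}
\gamma_{1}(B^{r})\geq\Phi\big(\Phi^{-1}(\gamma_{1}(B))+r\big),\qquad B\subset\R\ \text{Borel},\ r>0 .
\end{equation}

\subsection{Two-point curvature condition}

\begin{definition}\label{D:TP}
We say that $(M,g,\mu)$ satisfies $\TP(\omega)$ if, for every unit speed minimizing geodesic $\gamma$ defined on an open interval and for almost every pair $s<t$ in that interval,
\begin{equation}\label{E:TP}
\int_{s}^{t}\Ric_{\mm}(\dot\gamma,\dot\gamma)\,d\tau+(U\circ\gamma)'(t)-(U\circ\gamma)'(s)\geq\omega(t-s).
\end{equation}
\end{definition}

In dimension one, this concerns a probability density $h=e^{-V}$ on an open interval $J$ of length at most $D$, with $V$ locally Lipschitz and
\begin{equation}\label{E:TP1}
V'(y)-V'(x)\geq\omega(y-x)\qquad\text{for a.e.\ }x<y\text{ in }J.
\end{equation}
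We call such an $h$ an \emph{$\omega$-density}.

The spectral gap of the model is
\begin{equation}\label{E:lambda}
\lambda_{\omega}=\inf\left\{\frac{\int_{0}^{D/2}(f')^{2}e^{-W}dx}{\int_{0}^{D/2}f^{2}e^{-W}dx}\ :\ f\not\equiv0\text{ bounded and Lipschitz},\ f(0)=0\right\}.
\end{equation}
Indeed, odd test functions give one inequality, and $\mathrm{Var}_{\nu_{\omega}}(f)\leq\int(f-f(0))^{2}d\nu_{\omega}$ gives the other. We record two properties of the model.

\begin{lemma}\label{L:model}
If $\omega$ is convex and $\omega(0)\leq0$, then $\nu_{\omega}$ satisfies $\TP(\omega)$.
\end{lemma}

\begin{proof}
The function $w(x):=\omega(2x)/2$ is convex on $[0,D/2)$, has $w(0)\leq0$, and equals $W'$ on $(0,D/2)$. If $x<0<y$, then
\[
W'(y)-W'(x)=w(y)+w(-x)\geq2w\Big(\frac{y-x}{2}\Big)=\omega(y-x).
\]
If $0<x<y$, then
\[
w(y)-w(x)\geq w(y-x)-w(0)\geq2w\Big(\frac{y-x}{2}\Big)-2w(0)\geq\omega(y-x).
\]
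The case $x<y<0$ is symmetric. When $D=\infty$, the finiteness of $Z$ forces $w$ to be positive somewhere. By convexity $w$ then grows at least linearly, so the first moment is finite.
\end{proof}

\begin{lemma}\label{L:hardy}
Let $x_{0}\in(0,D/2)$. Suppose that $\int_{x_{0}}^{D/2}f^{2}e^{-W}\leq C_{0}\int_{x_{0}}^{D/2}(f')^{2}e^{-W}$ for all bounded Lipschitz $f$ with $f(x_{0})=0$. Then
\[
\frac1{\lambda_{\omega}}\leq C_{0}+\frac Z2\int_{0}^{x_{0}}e^{W}dx .
\]
\end{lemma}

\begin{proof}
Let $f(0)=0$, and let $a^{2}$ and $b^{2}$ be the integrals of $(f')^{2}e^{-W}$ over $(0,x_{0})$ and $(x_{0},D/2)$. Put $f_{1}(x):=f(\min\{x,x_{0}\})$ and $C_{1}:=\frac Z2\int_{0}^{x_{0}}e^{W}$. By Cauchy--Schwarz, $f_{1}^{2}\leq a^{2}\int_{0}^{x_{0}}e^{W}$ pointwise. In $L^{2}((0,D/2),e^{-W}dx)$ we therefore have
\[
\|f\|\leq\|f_{1}\|+\|f-f_{1}\|\leq\sqrt{C_{1}}\,a+\sqrt{C_{0}}\,b\leq\sqrt{C_{0}+C_{1}}\,\sqrt{a^{2}+b^{2}}.\qedhere
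\]
\end{proof}

\section{One-dimensional analysis}\label{S:oned}

Call an $\omega$-density \emph{regular} if $J=(a,b)$ with $b-a<D$ and $V$ is smooth on $[a,b]$. In this case \eqref{E:TP1} holds for all $x<y$.

Every $\omega$-density can be approximated by regular ones. Fix $[a,b]\subset J$ and let $V_{\ve}$ be the convolution of $V$ with a smooth probability kernel supported in $(-\ve,\ve)$. By Fubini's theorem, for a.e.\ $r>0$ the inequality $V'(x+r)-V'(x)\geq\omega(r)$ holds for a.e.\ $x$. Convolution preserves it, so by continuity $V_{\ve}$ satisfies \eqref{E:TP1} on $[a,b]$ for small $\ve$. Also $V_{\ve}\to V$ uniformly on $[a,b]$. After normalizing, letting $\ve\downarrow0$, and exhausting $J$, we obtain regular $\omega$-densities converging to $h$ in $L^{1}$.

For a density $h$ we denote by $H$ its distribution function. Let $S:\R\to(-D/2,D/2)$ be the increasing bijection pushing $\gamma_{1}$ to $\nu_{\omega}$. It is odd and $C^{1}$, it is $C^{2}$ on $(0,\infty)$, and $e^{-W(S)}S'=Z\varphi$. Hence $S'(0)=Z/\sqrt{2\pi}$ and
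\begin{equation}\label{E:S}
\frac{S''(t)}{S'(t)}=\frac12\,\omega(2S(t))\,S'(t)-t,\qquad t>0 .
\end{equation}

\begin{proposition}[Lower bound]\label{P:lower}
Let $h$ be a regular $\omega$-density and $T:=H^{-1}\circ\Phi$. Then
\begin{equation}\label{E:modulus}
T(s+t)-T(s-t)\leq2S(t)\qquad\text{for all }s\in\R,\ t\geq0 .
\end{equation}
In particular $h(x)\geq\frac{\sqrt{2\pi}}{Z}\,\I_{\gamma}(H(x))$ for all $x\in J$.
\end{proposition}

\begin{proof}
The map $T:\R\to(a,b)$ is smooth and increasing, and $e^{-V(T)}T'=\varphi$. Therefore
\begin{equation}\label{E:T}
\frac{T''(s)}{T'(s)}=V'(T(s))\,T'(s)-s .
\end{equation}
On $\R\times[0,\infty)$ consider
\[
G(s,t):=S^{-1}\Big(\frac{T(s+t)-T(s-t)}{2}\Big)-t,
\]
and suppose that $c:=\sup G>0$. Since $b-a<D$, we have $G(s,t)\leq S^{-1}(\frac{b-a}{2})-t$, so $G$ is negative for large $t$. For bounded $t$, $G(s,t)+t\to0$ uniformly as $|s|\to\infty$. Finally $G(s,0)=0$. Hence $c$ is attained at some $(s_{0},t_{0})$ with $t_{0}>0$.

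It follows that the function
\[
(s,t)\longmapsto T(s+t)-T(s-t)-2S(t+c)
\]
is nonpositive and vanishes at $(s_{0},t_{0})$. Put $x:=T(s_{0}-t_{0})$, $y:=T(s_{0}+t_{0})$ and $k:=S'(t_{0}+c)>0$. Then $y-x=2S(t_{0}+c)$. The first order conditions and the second order condition in $t$ give
\[
T'(s_{0}+t_{0})=T'(s_{0}-t_{0})=k,\qquad T''(s_{0}+t_{0})-T''(s_{0}-t_{0})\leq2S''(t_{0}+c).
\]
Divide the last inequality by $k$ and use \eqref{E:S} and \eqref{E:T}:
\[
k\,\big(V'(y)-V'(x)\big)-2t_{0}\leq k\,\omega(y-x)-2(t_{0}+c).
\]
As $c>0$, this contradicts \eqref{E:TP1}, and \eqref{E:modulus} is proved. Letting $t\downarrow0$ gives $T'\leq S'(0)$. This is the last claim, because $h(T)T'=\varphi$.
\end{proof}

\subsection{One-dimensional isoperimetric inequality}

\begin{theorem}\label{T:iso1}
If $h$ is an $\omega$-density, then $\mu=h\,dx$ satisfies \eqref{E:enlarge}.
\end{theorem}

\begin{proof}
Set $\delta:=2S^{-1}(r/2)$, which is the last term in \eqref{E:enlarge}. We must show that
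\begin{equation}\label{E:enlarge2}
\mu(A^{r})\geq\Phi\big(\Phi^{-1}(\mu(A))+\delta\big).
\end{equation}
Assume first that $h$ is regular, and let $B:=T^{-1}(A)$. If $|s-s'|<\delta$, then $|T(s)-T(s')|<2S(\delta/2)=r$ by \eqref{E:modulus}. Thus $B^{\delta}\subset T^{-1}(A^{r})$. Since $T$ pushes $\gamma_{1}$ to $\mu$, inequality \eqref{E:enlarge2} follows from \eqref{E:gauss}. For fixed $A$ and $r$, \eqref{E:enlarge2} is stable under $L^{1}$ convergence of the densities, which gives the general case.
\end{proof}

We turn to log-Lipschitz perturbations. Let $\mathcal F_{L}$ be the set of probability densities $h=e^{-\chi-u}$ on an open interval, with $\chi(x)-x^{2}/2$ convex and $u$ an $L$-Lipschitz function. For $v\in(0,1)$ define the two-piece density
\begin{equation}\label{E:twopiece}
h_{v}(x):=\I_{L}(v)\begin{cases}
e^{-x^{2}/2-(L+p_{v})x}, & x\leq0,\\[2pt]
e^{-x^{2}/2+(L-p_{v})x}, & x\geq0.
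\end{cases}
\end{equation}
By \eqref{E:IL}, it belongs to $\mathcal F_{L}$, gives mass $v$ to $(-\infty,0)$, and satisfies $h_{v}(0)=\I_{L}(v)$.

\begin{proposition}\label{P:lowerL}
The following hold:
\begin{itemize}
\item[i)] $\I_{L}(v)=\I_{L}(1-v)$, and $\I_{L}$ is increasing on $(0,1/2]$;
\item[ii)] $v\mapsto\I_{L}(v)/v$ is decreasing;
\item[iii)] if $h\in\mathcal F_{L}$, then $h(z)\geq\I_{L}(H(z))$ at every point $z$ of its domain.
\end{itemize}
\end{proposition}

\begin{proof}
The map $v\mapsto p_{v}$ is increasing and $p_{1-v}=-p_{v}$. Claim i) follows from
\[
\frac{1}{\I_{L}(v)}=2\int_{0}^{\infty}\cosh(p_{v}s)\,e^{Ls-s^{2}/2}\,ds,
\]
and claim ii) from $\I_{L}(v)/v=1/\vartheta(L+p_{v})$.

For iii), let $v:=H(z)$. There is $p\in\R$ such that $\chi(z+s)\geq\chi(z)+ps+s^{2}/2$ whenever $z+s$ is in the domain. Hence
\[
h(z+s)\leq h(z)\,e^{-ps-s^{2}/2+L|s|}.
\]
Integrating on each side of $z$ gives
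\[
v\leq h(z)\,\vartheta(L+p),\qquad 1-v\leq h(z)\,\vartheta(L-p).
\]
If $p\leq p_{v}$, the first inequality yields $h(z)\geq v/\vartheta(L+p_{v})=\I_{L}(v)$. If $p\geq p_{v}$, the second yields $h(z)\geq(1-v)/\vartheta(L-p_{v})=\I_{L}(v)$.
\end{proof}

\begin{theorem}\label{T:iso1L}
If $h\in\mathcal F_{L}$, $\mu=h\,dx$ and $\mu(A)=v\in(0,1)$, then $\mu^{+}(A)\geq\I_{L}(v)$.
\end{theorem}

\begin{proof}
Let $J$ be the domain of $h$. We may assume $\mu^{+}(A)<\infty$. Then $A$ and its closure in $J$ have the same measure and the same enlargements, so we may also assume that $A$ is closed in $J$.

Let $E\subset J$ be the set of points that are endpoints of components of $J\setminus A$. Considering finitely many components at a time, we see that
\[
\mu^{+}(A)\geq\sum_{z\in E}h(z).
\]
Since $h$ is continuous and positive, $E$ is locally finite in $J$. Thus each component of $J\setminus E$ is either contained in $A$ or disjoint from it. Put $w:=\min\{v,1-v\}$.

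\smallskip\noindent
{\bf Case 1.} Some $z\in E$ has $w\leq H(z)\leq1-w$. Then $h(z)\geq\I_{L}(H(z))\geq\I_{L}(w)=\I_{L}(v)$ by Proposition \ref{P:lowerL}.

\smallskip\noindent
{\bf Case 2.} The set $\{w\leq H\leq1-w\}$ lies in a component $(z_{-},z_{+})$ of $J\setminus E$. The masses $w_{-}$ and $w_{+}$ to the left and to the right of this component are smaller than $w$. One of the sets $A$ and $J\setminus A$ misses the component, so $w_{-}+w_{+}\geq w$. In particular $w_{\pm}>0$, and so $z_{\pm}\in E$. By Proposition \ref{P:lowerL},
\[
h(z_{-})+h(z_{+})\geq\I_{L}(w_{-})+\I_{L}(w_{+})\geq(w_{-}+w_{+})\frac{\I_{L}(w)}{w}\geq\I_{L}(v).\qedhere
\]
\end{proof}

\subsection{One-dimensional logarithmic Sobolev inequality}

The next lemma is the eigenvalue comparison of \cite{AC} with an additional quadratic term. This term has the same value at the two points selected by the maximum principle, and therefore cancels.

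\begin{lemma}\label{L:liouville}
Let $h=e^{-V}$ be a regular $\omega$-density on $(a,b)$, let $0<\rho<\lambda_{\omega}$, and let $\theta,c\in\R$. Then every $u\in C^{2}([a,b])$ solving
\begin{equation}\label{E:HJ}
u''-V'u'+\theta\,(u')^{2}=-\rho u+c,\qquad u'(a)=u'(b)=0,
\end{equation}
is constant.
\end{lemma}

\begin{proof}
Fix $\rho'\in(\rho,\lambda_{\omega})$, and let $\psi\in C^{2}([0,D/2))$ solve
\begin{equation}\label{E:psi}
\psi''(t)-\frac12\,\omega(2t)\,\psi'(t)=-\rho'\psi(t),\qquad\psi(0)=0,\quad\psi'(0)=1 .
\end{equation}
We claim that $\psi'>0$. If $\psi'(x_{0})=0$ for some $x_{0}<D/2$, an integration by parts gives $\int_{0}^{x_{0}}(\psi')^{2}e^{-W}=\rho'\int_{0}^{x_{0}}\psi^{2}e^{-W}$. Testing \eqref{E:lambda} with $\psi(\min\{x,x_{0}\})$ would then give $\lambda_{\omega}\leq\rho'$, which is false.

Suppose that $u$ is not constant. The function $-u$ solves an equation of the same form. After possibly replacing $u$ by $-u$, we thus have
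\[
C:=\sup_{a\leq x<y\leq b}\frac{u(y)-u(x)}{2\psi\big(\frac{y-x}{2}\big)}\in(0,\infty).
\]
Choose $C'$ with $C\rho/\rho'<C'<C$. The function
\[
G(x,y):=u(y)-u(x)-2C'\psi\Big(\frac{y-x}{2}\Big),\qquad a\leq x\leq y\leq b,
\]
has a positive maximum, attained at some $(x,y)$ with $x<y$. Put $t:=(y-x)/2$. If $y=b$, then $\partial_{y}G=-C'\psi'(t)<0$. If $x=a$, then $\partial_{x}G=C'\psi'(t)>0$. Both are impossible at a maximum, so $a<x<y<b$.

The first order conditions, and the second order condition along $\ve\mapsto(x-\ve,y+\ve)$, give
\[
u'(x)=u'(y)=C'\psi'(t)>0,\qquad u''(y)-u''(x)\leq2C'\psi''(t).
\]
Subtract \eqref{E:HJ} at $x$ from \eqref{E:HJ} at $y$. The quadratic terms cancel, and \eqref{E:TP1} and \eqref{E:psi} yield
\[
-\rho\,\big(u(y)-u(x)\big)\leq2C'\psi''(t)-\omega(2t)\,C'\psi'(t)=-2\rho'C'\psi(t).
\]
Since $u(y)-u(x)\leq2C\psi(t)$, we get $\rho C\geq\rho'C'$, against the choice of $C'$.
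\end{proof}

\begin{theorem}\label{T:lsi1}
If $h$ is an $\omega$-density, then $\mu=h\,dx$ satisfies $\rho(\mu)\geq\lambda_{\omega}$.
\end{theorem}

\begin{proof}
Assume first that $h$ is regular, and fix $0<\rho<\lambda_{\omega}$. Following \cite{Rothaus}, we minimize
\[
\mathcal E(f):=2\int(f')^{2}\,d\mu-\rho\int f^{2}\log f^{2}\,d\mu
\]
over $f\in W^{1,2}(a,b)$ with $\int f^{2}d\mu=1$. For such $f$ we have
\[
\int f^{2}\log f^{2}\,d\mu\leq2\log\|f\|_{\infty},\qquad \|f\|_{\infty}\leq1+C\|f'\|_{L^{2}(\mu)},
\]
with $C$ depending on $h$. Minimizing sequences are therefore bounded in $W^{1,2}$ and have uniformly convergent subsequences. So a minimizer $f$ exists, and passing to $|f|$ we may take $f\geq0$.

The function $s\mapsto s^{2}\log s^{2}$ is $C^{1}$. The Euler--Lagrange equation then shows that $f\in C^{2}([a,b])$ and that, for some constant $c$,
\[
f''-V'f'=-\rho f\log f+cf,\qquad f'(a)=f'(b)=0 .
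\]
We check that $f>0$. At a zero of $f$ we also have $f'=0$. By the equation, $y:=f^{2}+(f')^{2}$ satisfies $|y'|\leq C\,y\,(1+|\log y|)$. Osgood's criterion would then force $y\equiv0$, which is impossible.

Hence $u:=\log f$ solves \eqref{E:HJ} with $\theta=1$, and it is constant by Lemma \ref{L:liouville}. So $f\equiv1$ and $\min\mathcal E=0$. This is \eqref{E:LSI} with constant $\rho$, and we let $\rho\uparrow\lambda_{\omega}$.

For a general $\omega$-density and a bounded $f\in C^{1}(J)$, apply this result to the normalized densities $e^{-V_{\ve}}$ on $[a,b]\subset J$. First let $\ve\downarrow0$, using uniform convergence. Then let $[a,b]$ exhaust $J$, using dominated convergence for the entropy and monotone convergence for the energy.
\end{proof}

\section{Isoperimetric and logarithmic Sobolev inequalities}\label{S:final}

We use Klartag's localization theorem \cite[Theorem 1.2 and Section 3.3]{Klartag} in the following form. Let $(M,g,\mm)$ be as in Section \ref{S:back}, and let $f\in L^{1}(\mm)$ satisfy $\int f\,d\mm=0$ and $\int|f|\,\sfd(x_{0},\cdot)\,d\mm<\infty$ for some $x_{0}\in M$. Then there is a disintegration $\mm=\int\mm_{\alpha}\,\qq'(d\alpha)$ such that, for $\qq'$-a.e.\ $\alpha$:
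\begin{itemize}
\item[-] $\int f\,d\mm_{\alpha}=0$;
\item[-] either $\mm_{\alpha}$ is concentrated on one point, or it is the image of $e^{-\Psi_{\alpha}}dt$ under a unit speed minimizing geodesic $\gamma_{\alpha}:J_{\alpha}\to M$, where $J_{\alpha}$ is an open interval, $\Psi_{\alpha}$ is smooth, and
\begin{equation}\label{E:needle}
\Psi_{\alpha}''\geq\Ric_{\mm}(\dot\gamma_{\alpha},\dot\gamma_{\alpha}).
\end{equation}
\end{itemize}
Theorem 1.2 of \cite{Klartag} has a constant lower bound for $\Ric_{\mm}$ on the right-hand side of \eqref{E:needle}, and this version suffices for Corollary \ref{C:examples} and Theorem \ref{T:profile}. The pointwise form is proved in Section 3.3 of that paper. In dimension one no decomposition is needed.

Let $F$ be a bounded Borel function with $\int F\,d\mu=0$. We apply the theorem to $f=Fe^{-U}$ and normalize the measures $e^{-U}\mm_{\alpha}$, which are finite for a.e.\ $\alpha$. This gives probability measures $\qq$ and $\mu_{\alpha}$ such that
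\begin{equation}\label{E:disint}
\mu=\int\mu_{\alpha}\,\qq(d\alpha),\qquad\int F\,d\mu_{\alpha}=0\quad\text{for $\qq$-a.e.\ }\alpha .
\end{equation}
Almost every $\mu_{\alpha}$ is either a Dirac mass or the image under $\gamma_{\alpha}$ of a density $h_{\alpha}$ proportional to $e^{-\Psi_{\alpha}-U\circ\gamma_{\alpha}}$. If $\TP(\omega)$ holds, integrating \eqref{E:needle} and using \eqref{E:TP} shows that $h_{\alpha}$ is an $\omega$-density. If $\Ric_{\mm}\geq1$ and $U$ is $L$-Lipschitz, then $h_{\alpha}\in\mathcal F_{L}$.

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $v:=\mu(A)$, and take $F:=\mathbf 1_{A}-v$ in \eqref{E:disint}. Then $\mu_{\alpha}(A)=v\in(0,1)$ for a.e.\ $\alpha$, which excludes Dirac masses. Since $\gamma_{\alpha}$ is an isometric embedding, it maps the $r$-enlargement of $\gamma_{\alpha}^{-1}(A)$ into $A^{r}$. By Theorem \ref{T:iso1},
\[
\mu(A^{r})=\int\mu_{\alpha}(A^{r})\,\qq(d\alpha)\geq\Phi\big(\Phi^{-1}(v)+2S^{-1}(r/2)\big).
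\]
This is \eqref{E:enlarge}. Differentiating the right-hand side at $r=0$, with $S'(0)=Z/\sqrt{2\pi}$, gives \eqref{E:iso}.

Next let $f$ be bounded and $C^{1}$ with $\int f^{2}d\mu=1$, and take $F:=f^{2}-1$. Then $\int f^{2}d\mu_{\alpha}=1$ for a.e.\ $\alpha$, and therefore
\[
\lambda_{\omega}\int f^{2}\log f^{2}\,d\mu_{\alpha}\leq2\int|\nabla f|^{2}\,d\mu_{\alpha}.
\]
Indeed, for a Dirac mass the left-hand side vanishes. In the other case the inequality follows from Theorem \ref{T:lsi1} and $|(f\circ\gamma_{\alpha})'|\leq|\nabla f|\circ\gamma_{\alpha}$. Integrating in $\alpha$ proves \eqref{E:mainLSI}.

Finally, let $\omega$ be convex with $\omega(0)\leq0$. The model satisfies $\TP(\omega)$ by Lemma \ref{L:model}. The equalities in \eqref{E:enlarge} and \eqref{E:iso} follow from its symmetry and from $W(0)=0$. Taking $f=1+\ve f_{0}$ in \eqref{E:LSI} and letting $\ve\to0$ shows that the logarithmic Sobolev constant never exceeds the spectral gap. Hence $\rho(\nu_{\omega})=\lambda_{\omega}$.
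\end{proof}

\begin{proof}[Proof of Theorem \ref{T:profile}]
Use again $F:=\mathbf 1_{A}-v$ with $v=\mu(A)$, and choose $r_{k}\downarrow0$ realizing $\mu^{+}(A)$. By Fatou's lemma and Theorem \ref{T:iso1L},
\[
\mu^{+}(A)\geq\int\liminf_{k\to\infty}\frac{\mu_{\alpha}(A^{r_{k}})-v}{r_{k}}\,\qq(d\alpha)\geq\I_{L}(v).
\]
Equality holds for $\mu=(h_{v}\,dx_{1})\otimes\gamma_{n-1}$ and $A=\{x_{1}<0\}$, with $h_{v}$ as in \eqref{E:twopiece}.
\end{proof}

It remains to identify $\omega$ in the examples.

\begin{proof}[Proof of Corollary \ref{C:examples}]
{\bf Part i).} Take $\mm$ to be the Lebesgue measure. Along a unit speed line $\gamma$, the density of $\mu$ has the form
\[
e^{-U(\gamma(t))}=e^{-t^{2}/2+ct}\int_{[-R,R]}e^{zt}\,\tilde\sigma(dz)
\]
for some $c\in\R$ and some finite positive measure $\tilde\sigma$. Thus $(U\circ\gamma)'(t)=t-c-q(t)$, where $q(t)$ is the mean of the probability measure proportional to $e^{zt}\tilde\sigma(dz)$. Its variance is $q'(t)$, so $0\leq q'\leq R^{2}-q^{2}$.

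Either $q$ is constant, or $|q|<R$ and $\mathrm{artanh}(q/R)$ has derivative in $[0,R]$. For $a\leq b$ we have
\[
\tanh b-\tanh a=\frac{2\sinh(b-a)}{\cosh(b+a)+\cosh(b-a)}\leq2\tanh\frac{b-a}{2}.
\]
In both cases $q(t)-q(s)\leq2R\tanh(R(t-s)/2)$ for $s<t$. So $\mu$ satisfies $\TP(\omega)$ with $D=\infty$ and
\[
\omega(r)=r-2R\tanh\frac{Rr}{2},\qquad e^{-W(x)}=e^{-x^{2}/2}\cosh(Rx),\qquad Z=\sqrt{2\pi}\,e^{R^{2}/2}.
\]
The model is $\frac12N(-R,1)+\frac12N(R,1)$, and Theorem \ref{T:main} gives $\rho(\mu)\geq\lambda_{\omega}$. For two equal atoms at distance $2R$, the measure $\mu$ is $\nu_{\omega}\otimes\gamma_{n-1}$ up to an isometry. Test functions of the first variable then give equality.

On $[R,\infty)$ the weight $e^{-W}$ is a constant multiple of $(1+e^{-2Rx})\varphi(x-R)$. By the Gaussian Poincar\'e inequality for odd functions, Lemma \ref{L:hardy} applies with $x_{0}=R$ and $C_{0}=2$. Moreover
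\[
\frac Z2\int_{0}^{R}e^{W}dx=\sqrt{\frac\pi2}\;\frac{e^{R^{2}/2}}{R}\int_{0}^{R^{2}}\frac{e^{y^{2}/(2R^{2})}}{\cosh y}\,dy .
\]
The last integrand is at most $2e^{-y/2}$. So the integral is at most $4$, and it tends to $\pi/2$ as $R\to\infty$. This gives the upper bounds for $1/\lambda_{\omega}$.

For the matching lower bound, test \eqref{E:lambda} with $f(x):=\int_{0}^{\min\{x,x_{0}\}}e^{W}$:
\begin{equation}\label{E:test}
\frac1{\lambda_{\omega}}\geq\frac{f(x_{0}/2)^{2}}{f(x_{0})}\int_{x_{0}/2}^{\infty}e^{-W}dx .
\end{equation}
As $x_{0}=R\to\infty$, we have $f(x_{0}/2)\sim f(x_{0})$ and $\int_{x_{0}/2}^{\infty}e^{-W}\sim Z/2$. The asymptotic formula follows.

\smallskip\noindent
{\bf Part ii).} Here $\TP(\omega)$ holds with $D=\infty$ and
\[
\omega(r)=r-2L,\qquad e^{-W(x)}=e^{-x^{2}/2+L|x|},\qquad Z=2\sqrt{2\pi}\,\Phi(L)\,e^{L^{2}/2}.
\]
The first moment of $\mu$ is finite because $\mm$ has Gaussian tails. Sharpness is shown by $\nu_{\omega}\otimes\gamma_{n-1}$. Lemma \ref{L:hardy} applies with $x_{0}=L$ and $C_{0}=1$, and
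\[
\frac Z2\int_{0}^{L}e^{W}dx=\sqrt{2\pi}\,\Phi(L)\int_{0}^{L}e^{s^{2}/2}\,ds .
\]
The matching lower bound comes from \eqref{E:test} as before.

\smallskip\noindent
{\bf Part iii).} By \cite[Theorem 1.5]{AC}, for distinct $x,y\in\Omega$,
\[
\Big\langle\nabla\log\phi(y)-\nabla\log\phi(x),\frac{y-x}{|y-x|}\Big\rangle\leq-\frac{2\pi}{D}\tan\frac{\pi|y-x|}{2D}.
\]
Hence $\phi^{2}dx$ satisfies $\TP(\omega)$ with
\[
\omega(r)=\frac{4\pi}{D}\tan\frac{\pi r}{2D},\qquad e^{-W(x)}=\cos^{2}\frac{\pi x}{D},\qquad Z=\frac D2 .
\]
If $f(0)=0$, the function $k(x):=f(x)\cos(\pi x/D)$ vanishes at $0$ and at $D/2$, and
\[
\int_{0}^{D/2}(f')^{2}e^{-W}=\int_{0}^{D/2}(k')^{2}-\frac{\pi^{2}}{D^{2}}\int_{0}^{D/2}k^{2}\geq\frac{3\pi^{2}}{D^{2}}\int_{0}^{D/2}k^{2}.
\]
Equality holds for $f(x)=\sin(\pi x/D)$, so $\lambda_{\omega}=3\pi^{2}/D^{2}$. Since $\omega$ is convex and $\omega(0)=0$, all the claims follow from Theorem \ref{T:main}.
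\end{proof}

\begin{remark}
Consider the standard class of \cite{Eberle}: $U\in C^{1}(\R^{n})$, and $\langle\nabla U(y)-\nabla U(x),y-x\rangle$ is at least $-L|y-x|^{2}$ for $|y-x|\leq R$ and at least $K|y-x|^{2}$ otherwise, with $K,L,R>0$. Take $\omega(r)=-Lr$ on $[0,R]$ and $\omega(r)=Kr$ on $[R+\delta,\infty)$, with linear interpolation in between. Lemma \ref{L:hardy} applies with $x_{0}=(R+\delta)/2$ and $C_{0}=1/K$. Letting $\delta\downarrow0$ gives
\[
\frac1{\rho(\mu)}\leq\frac1K+\frac R2\Big(\frac R2+\sqrt{\frac{\pi}{2K}}\Big)e^{LR^{2}/8}.
\]
The exponent $LR^{2}/8$ is the one found in \cite{Eberle} for the rate of Wasserstein contraction.
\end{remark}

\end{document}
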